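# Wulff and Winterbottom constructions for general finite range lattice models: an entropy approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the variational theory of phase coexistence for finite range lattice models in dimension $d\ge2$, without symmetry, correlation inequalities or a random cluster representation. If a model has finitely many pure phases, each a factor of an i.i.d. field, then its surface tensions and wall free energies exist and give the exact surface order cost of every phase partition. A tightness condition then yields a large deviation principle and, at fixed particle number, the Wulff and Winterbottom shapes. Both hypotheses hold throughout the Pirogov–Sinai regime. For nearest neighbour models with positive definite bond weights in $d\ge3$, the first hypothesis implies the second at every temperature.

## 1. Introduction and Results

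### 1.1 The variational problem

Suppose that $q$ phases coexist in the container $D=[0,1]^d$. A macroscopic state is a partition $u:D\to\{1,\dots,q\}$ into sets of finite perimeter; we write $u\in BV$. Thermodynamics assigns to it the energy

$$
\mathcal W(u)=\int_{J_u}\tau_{u^-u^+}(n)\,d\mathcal H^{d-1}+\sum_F\int_F w_F(u)\,d\mathcal H^{d-1}.\tag{1.1}
$$

Here $J_u$ is the jump set inside $D$, the normal $n$ points from the phase $u^-$ to the phase $u^+$, and $F$ runs over the faces of $D$. The functions $\tau_{ij}$ are the surface tensions and the numbers $w_F(i)$ are the wall free energies.

For a crystal of phase 2 in a vapour of phase 1, above a substrate $F=\{x_d=0\}$, put $\tau=\tau_{21}$, $\Delta=w_F(2)-w_F(1)$ and

$$
\mathcal K=\bigcap_n\{x:\ x\cdot n\le\tau(n)\},\qquad \mathcal K_\Delta=\mathcal K\cap\{x_d\ge-\Delta\}.
$$

The predicted crystal is a dilate of $\mathcal K_\Delta$ [Wi]. There are three regimes:

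1. *Complete drying*, $\Delta=\tau(-e_d)$: the crystal has the Wulff shape $\mathcal K$.
2. *Partial wetting*, $-\tau(e_d)<\Delta<\tau(-e_d)$: the truncated crystal rests on the substrate.
3. *Complete wetting*, $\Delta=-\tau(e_d)$: the crystal spreads into a film.

This prediction involves neither ferromagnetism nor a symmetry between the phases. Our aim is a microscopic derivation which does not use them either.

### 1.2 Other microscopic derivations

The planar Ising model is treated in [DKS, IS] and, with a substrate, in [PV]. The method of [DKS] extends to planar Pirogov–Sinai models, see [Sh]. In higher dimensions the $\mathbb L_1$-theory covers percolation [Ce], the Ising model [Bo1, CP1] and the ordered Potts phases [CP2]. Bodineau, Ioffe and Velenik [BIV2], whose paper is our starting point, added a substrate for finite range Ising ferromagnets. For the Ising model the hypotheses of these works were later verified at all subcritical temperatures [Bo2, Bo3].

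This theory rests on the FK representation and on Pisztora's coarse graining [Pi]. The standard proofs that the surface tension exists [MMR] and is positive [LP] use correlation inequalities, as do the recent surface order bounds for even real-valued spin models [GKPPS].

The extension to the Pirogov–Sinai class is among the open problems of the review [BIV1]. The closest earlier result is due to Bodineau and Presutti [BP]. They define the surface tension and prove the Wulff construction, in every dimension, for a low temperature two-phase model without spin flip symmetry. Surface entropies were used to bound large deviations of general Markov fields in [FO], without identifying the rate.

### 1.3 Microscopic model: Bulk phases

Spins take values in a finite set $\Sigma$. The interaction is a function $\Phi:\Sigma^{\{0,1\}^d}\to\mathbb R$, attached to every unit cube of $\mathbb Z^d$; it includes the inverse temperature. Every periodic, real-valued, finite range interaction takes this form after *grouping*, that is, after treating the cubes of a coarser lattice as sites.

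A *region* $A$ is a finite union of closed unit lattice cubes, and $H_A$ is the sum of $\Phi$ over these cubes. We write $|A|$ for its volume and $|\partial A|$ for its area. A *plaquette* is a face of a unit cube. For $X\subset\mathbb R^d$, $\sigma_X$ is the restriction of $\sigma$ to the sites of $X$, and $\#X$ is their number. Shannon entropy is denoted by $S$, shifts by $\theta_x$ and the pressure by $p$.

**(A)** *There are finitely many ergodic translation invariant Gibbs measures $\mu_1,\dots,\mu_q$, and each is a factor of an i.i.d. field.*

No rate of mixing is assumed. Periodic phases are included by grouping. Assumption (A) survives further grouping: a Gibbs measure invariant under a sublattice is absolutely continuous with respect to its average over $\mathbb Z^d$, and the $\mu_i$ are ergodic under every sublattice.

If $h_i$ is the specific entropy of $\mu_i$, the variational principle [Ge] gives $p=h_i-\mu_i(\Phi)$.

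### 1.4 Microscopic model: Surface tension

Let $\sigma^1,\dots,\sigma^q$ be independent samples of $\mu_1,\dots,\mu_q$. A labelling $u$ of the sites by phases defines the *patchwork* $\sigma^u_x=\sigma_x^{u(x)}$. Let $Z_A(\sigma)$ be the sum of $e^{-H_A}$ over the interior spins of $A$, with boundary condition $\sigma_{\partial A}$.

**Proposition 1.1.** *Assume (A), and let $i\ne j$. Cut $Q=[0,L]^d$ by the hyperplane $\Pi$ through its centre with unit normal $n$. Let $u=j$ on the side to which $n$ points and $u=i$ elsewhere. Then*

$$
\tau_{ij}(n)=\lim_{L\to\infty}\frac{pL^d-\mathbb E\log Z_Q(\sigma^u)-\frac12S(\sigma^u_{\partial Q})}{\mathcal H^{d-1}(\Pi\cap Q)}
$$

*exists, is continuous in $n$, and satisfies $\tau_{ij}(n)=\tau_{ji}(-n)$.*

Half of the boundary entropy replaces the usual normalization by a pure phase partition function. We set $\tau_{ii}=0$.

### 1.5 Microscopic model: Wall free energy

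The system occupies $D_N=[0,N]^d$. Each face $F$ is of one of two kinds.

* A *substrate* carries an arbitrary interaction $\Psi_F$, attached to each of its plaquettes. After grouping, this covers periodic boundary conditions of fixed spins and finite range boundary fields of any signs.
* An *open* face is in contact with the vapour. The spins on the open faces are frozen to the restriction $\xi$ of a sample of $\mu_1$.

Let $H_N$ be the total energy and $\mathbb P_N^\xi$ the Gibbs measure. Let $Z_N^\xi(\mathcal E)$ be the partition function restricted to an event $\mathcal E$.

**Proposition 1.2.** *Assume (A). Let $Q$ be a cube of side $L$ standing on a substrate $F$, and let $\partial'Q$ be the union of its other faces. Freeze only the spins on $\partial'Q$, and include $\Psi_F$ in $Z_Q$. Then the following limit exists:*

$$
w_F(i)=\lim_{L\to\infty}L^{1-d}\Big(pL^d-\mathbb E\log Z_Q(\sigma^i)-\tfrac12S(\sigma^i_{\partial'Q})\Big).
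$$

Let $s_i^k$ be the entropy per site of the restriction of $\mu_i$ to $\{x_k=0\}$. For an open face with outer normal $n_F=\pm e_k$ we put

$$
w_F(i)=\tau_{i1}(n_F)+\tfrac12s_1^k.\tag{1.2}
$$

### 1.6 The result

The $\mu_i$ are linearly independent. We can therefore fix a local function $g$, with values in $\mathbb R^q$, such that $\mu_i(g)$ is the $i$-th unit vector $\mathbf e_i$. The *profile* $\rho_N:D\to\mathbb R^q$ equals $g(\theta_x\sigma)$ on $(x+[0,1)^d)/N$ if this depends only on interior spins of $D_N$, and is zero otherwise.

Profiles belong to the ball $\mathcal X$ of radius $\|g\|_\infty$ in $L^\infty(D;\mathbb R^q)$. Fix a metric $\operatorname{dist}$ for its compact weak-$*$ topology. We identify a partition $u$ with $\mathbf e_u\in\mathcal X$, and set $\mathcal W=+\infty$ outside $BV$.

**(B)** *For every $\rho\in\mathcal X\setminus BV$,*

$$
\lim_{\delta\to0}\limsup_{N\to\infty}N^{1-d}\log\mathbb P_N^\xi\big(\operatorname{dist}(\rho_N,\rho)<\delta\big)=-\infty .
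$$

Changing the walls or $\xi$ changes the law of the interior spins by a factor of at most $e^{CN^{d-1}}$. So (B) is a property of the bulk interaction. It is clearly necessary for a large deviation principle with rate (1.1). Write

$$
Y_N(\mathcal E)=N^{1-d}\big(pN^d-\log Z_N^\xi(\mathcal E)\big).
$$

**Theorem 1.3.** *Assume (A).*

*(i) For every $u\in BV$,*

$$
\lim_{\delta\to0}\limsup_{N\to\infty}\mathbb E\,\big|Y_N\big(\operatorname{dist}(\rho_N,u)<\delta\big)-\mathcal W(u)\big|=0.
$$

*(ii) Assume also (B). Then $\mathcal W$ is lower semicontinuous, and $\tau_{ij}(n)+\tau_{ji}(n)>0$ for $i\neq j$. Under $\mathbb P_N^\xi$, the profile satisfies the large deviation principle with speed $N^{d-1}$ and rate $\mathcal W-\min\mathcal W$.*

If there are open faces, the bounds in (ii) hold in probability with respect to $\xi$.

For the canonical ensemble, let the range of $\mathfrak n:\Sigma\to\mathbb Z$ be an interval of integers. Let $\mathcal N$ be the sum of $\mathfrak n(\sigma_x)$ over the interior sites, and put $m_i=\mu_i(\mathfrak n)$.

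**Theorem 1.4.** *Assume (A), (B), $q=2$ and $m_1\ne m_2$. Let $0<v<1$, and let the integers $t_N$ satisfy $t_N/N^d\to(1-v)m_1+vm_2$. Let $\mathcal M_v$ be the set of minimizers of $\mathcal W$ subject to $|\{u=2\}|=v$.*

*(i) For every $\varepsilon>0$ there is $c>0$ such that, with $\xi$-probability tending to one,*

$$
\mathbb P_N^\xi\big(\operatorname{dist}(\rho_N,\mathcal M_v)\ge\varepsilon\ \big|\ \mathcal N=t_N\big)\le e^{-cN^{d-1}}.
$$

*(ii) Let the bottom face be a substrate and the others open. Then $-\tau(e_d)\le\Delta\le\tau(-e_d)$. Suppose that $\Delta>-\tau(e_d)$ and that the dilate of $\mathcal K_\Delta$ of volume $v$ fits in $D$. Then the minimizing crystals are its translates in $D$, resting on the substrate unless $\Delta=\tau(-e_d)$.*

The last theorem verifies the hypotheses.

**Theorem 1.5.** *(i) Let $d\ge2$, and let $\Phi_0,\Phi_1$ be periodic finite range interactions. Suppose that $\Phi_0$ has finitely many periodic ground states and satisfies the Peierls condition. If $\beta$ is large, and $\Phi_1$ is small given its range and period, then $\beta(\Phi_0+\Phi_1)$ satisfies (A) and (B).*

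*(ii) Let $d\ge3$. Consider a model with Boltzmann weight*

$$
\prod_xa(\sigma_x)\prod_{k=1}^d\prod_xU_k(\sigma_x,\sigma_{x+e_k}),
$$

*where $a>0$ and the $U_k$ are symmetric positive definite matrices with positive entries. If (A) holds, possibly after grouping, then so does (B).*

Part (i) places no restriction on the number of coexisting phases. Part (ii) is not perturbative. Here are two applications of it, for $d\ge3$.

* **Potts model.** Assumption (A) holds at all but countably many $\beta>\beta_c$ [Pf, HJL], and no slab percolation hypothesis is needed. With sufficiently many colours, (A) also holds at $\beta_c$ [Ma, HJL]. Theorem 1.3 then describes the coexistence of the disordered phase with the ordered ones.
* **Asymmetric ferromagnets.** Take finitely many real spin values, bond weight $e^{\beta\sigma_x\sigma_y}$ with $\beta>0$, and arbitrary site weights, as in the Blume–Capel model in a field. Assumption (A) holds whenever there are exactly two pure phases. Indeed, these are the minimal and maximal states, and monotone coupling from the past makes them factors of i.i.d. fields, as in [HJL].

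### 1.7 Structure of the paper and further remarks

Section 2 replaces FK decoupling by Ornstein's theory. A law which has almost minimal free energy and the local statistics of a phase can be coupled to that phase with few disagreements. This lets us cut and glue along most hyperplanes at negligible cost, in the spirit of the minimal section argument of [BBBP]. Section 3 proves Theorem 1.5. Section 4 proves Theorems 1.3 and 1.4.

We obtain no information on Hausdorff convergence or on fluctuations, and hard-core interactions are not covered. We do not know whether the second half of (A) can be dropped; see [HS, Au] on the Bernoulli property of Gibbs measures.

Throughout, $C$ and $c$ are positive constants independent of the scales, and $\varepsilon_K$ denotes a quantity tending to zero as $K\to\infty$.

## 2. Entropy representation

Only (A) is assumed in this section.

### 2.1 Representation of the bulk states

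For two laws on $\Sigma^X$, let $\mathfrak d$ be the least expected number of disagreeing sites over all couplings. If a coupling disagrees at $x$ with probability $b_x$, Fano's inequality gives

$$
|S(\sigma_X)-S(\sigma'_X)|\le C\sum_{x\in X}\sqrt{b_x}.\tag{2.1}
$$

We use the theorem that a finite-valued factor $\mu$ of an i.i.d. field is *finitely determined* [OW]. That is, if ergodic measures $\nu_n$ converge to $\mu$ weakly and in specific entropy, then there are translation invariant couplings of $\nu_n$ and $\mu$ with $\mathbb P(\sigma_0\ne\sigma_0')\to0$.

Let $B$ be a cube with $L^d$ sites and $\lambda$ a law on $\Sigma^B$. Put $f_B(\lambda)=pL^d+\lambda(H_B)-S(\lambda)$. Always $f_B\ge-CL^{d-1}$, and $f_B\le CL^{d-1}$ for a Gibbs law with any boundary condition. Let $\bar g_B$ be $L^{-d}$ times the sum of the translates of $g$ supported in $B$.

**Lemma 2.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that*

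$$
L\ge1/\delta,\quad f_B(\lambda)\le\delta L^d,\quad|\lambda(\bar g_B)-\mathbf e_i|\le\delta\quad\Longrightarrow\quad\mathfrak d(\lambda,\mu_i)\le\varepsilon L^d.
$$

*Proof.* Take laws $\lambda_n$ satisfying the hypotheses with $\delta_n\to0$. Tile the lattice with independent samples of $\lambda_n$ and shift the tiling uniformly. The resulting ergodic measure $\nu_n$ has specific entropy $S(\lambda_n)/L_n^d\ge p+\nu_n(\Phi)-o(1)$.

By upper semicontinuity of entropy and the variational principle, every limit point of $\nu_n$ is a Gibbs measure. Its mean of $g$ is $\mathbf e_i$, so it equals $\mu_i$. It follows that the specific entropies converge to $h_i$, and we may use the couplings provided by finite determination.

Extend such a coupling, translation invariantly, to include the shift of the tiling, and condition on this shift being zero. The second marginal is then invariant under $L_n\mathbb Z^d$ and absolutely continuous with respect to $\mu_i$. Hence it is still $\mu_i$. Restricting to one tile gives $\mathfrak d(\lambda_n,\mu_i)=o(L_n^d)$. ∎

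Call a law $\nu$ on the spins of $D_N$ *admissible* if its marginal on the open faces is the law of $\xi$. Its free energy is

$$
\mathcal F_N(\nu)=pN^d+\nu(H_N)-S_\nu(\sigma\mid\xi).
$$

**Lemma 2.2.** *Let $u$ be a measurable partition and $\varepsilon>0$. There is $\delta>0$ with the following property for large $N$. Any two admissible laws satisfying $\mathcal F_N\le\delta N^d$ and $\mathbb E\operatorname{dist}(\rho_N,u)\le\delta$ have a coupling with the same $\xi$ and at most $\varepsilon N^d$ expected disagreements.*

*Proof.* Let $\delta_1$ be given by Lemma 2.1 for $\varepsilon/10$. Divide $D$ into $m^d$ equal cubes with labels $i_\alpha$. Choose $m$ so that $u$ differs from this step function on a set of measure at most $c\varepsilon\delta_1$, with $c$ small. Let $B_\alpha$ be corresponding disjoint lattice cubes in the interior of $D_N$. They cover all but $O(mN^{d-1})$ sites.

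Under either law, let $\lambda_\alpha$ be the conditional law of $\sigma_{B_\alpha}$ given $\xi$ and the earlier cubes. The chain rule gives

$$
\sum_\alpha\mathbb Ef_{B_\alpha}(\lambda_\alpha)\le\delta N^d+CmN^{d-1},
$$

and every term is bounded below by a surface term. Moreover $\mathbb E|\lambda_\alpha(\bar g_{B_\alpha})-\mathbf e_{i_\alpha}|\le\mathbb E|\bar g_{B_\alpha}-\mathbf e_{i_\alpha}|$. For small $\delta$ and large $N$, the average of the right side over $\alpha$ is at most $Cc\varepsilon\delta_1$.

By Markov's inequality, the expected fraction of cubes violating the hypotheses of Lemma 2.1 is at most $\varepsilon/10$. Couple the cubes one after another to independent samples of the $\mu_{i_\alpha}$, independent of $\xi$. The reference law is the same for both measures, so the two couplings can be glued. ∎

The next lemma is a form of Følner independence, proved for Bernoulli Markov fields in [HS].

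**Lemma 2.3.** *Fix $i$ and $k$. The cube $B=\{1,\dots,K\}^d$ has a slice $T=B\cap\{x_k=t\}$ such that, under $\mu_i$,*

$$
\mathbb E\,\mathfrak d\big(\mu_i(\sigma_T\in\cdot\mid\sigma_{B^c}),\mu_i(\sigma_T\in\cdot)\big)\le\varepsilon_KK^{d-1}.
$$

*Consequently, both $S(\sigma_T)$ and $S(\sigma_T\mid\sigma_{B^c})$ equal $(s_i^k+o(1))K^{d-1}$.*

*Proof.* The conditional law of $\sigma_B$ given $\sigma_{B^c}$ is a Gibbs law. By the ergodic theorem it satisfies the hypotheses of Lemma 2.1 with probability tending to one. Its expected distance to $\mu_i$ is therefore $o(K^d)$. Take the best slice and apply (2.1). ∎

### 2.2 Representation of the boundary terms

Let $\Gamma$ be a finite union of plaquettes and $u$ a labelling. Define $s(u;\Gamma)$ by adding $s^k_{u(x)}$ for each plaquette of $\Gamma$, where $e_k$ is its normal and $x$ its minimal corner.

Given a further set of sites $\Lambda$, call a site $x\in\Gamma$ *regular* if, inside $x+[-3K,3K]^d$, the labelling is constant, $\Lambda$ has no points, and $\Gamma$ coincides with a coordinate hyperplane.

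**Lemma 2.4.** $\ |S(\sigma^u_\Gamma\mid\sigma^u_\Lambda)-s(u;\Gamma)|\le\varepsilon_K\#\Gamma+C\,\#\{\text{irregular sites of }\Gamma\}.$

*Proof.* Tile each lattice hyperplane by squares of $K^{d-1}$ sites. For each regular site, keep the tile of its own hyperplane which contains it. These tiles are disjoint and lie in $\Gamma$. Each is the slice of Lemma 2.3 in a cube on which $u$ is constant and which meets $\Gamma\cup\Lambda$ only in that tile.

Subadditivity gives the upper bound. For the lower bound, apply the chain rule to the tiles and enlarge each conditioning to all spins outside the corresponding cube. ∎

From now on a region $A$ lies in an ambient set, which is $\mathbb R^d$, $D_N$, or a half-space bounded by one wall. Let $\partial'A$ be the union of the plaquettes separating $A$ from the rest of the ambient set. A site of $A$ is *frozen* if it lies on $\partial'A$ or on an open wall. The partition function $Z_A$ sums over the other spins and includes the substrate terms. Labellings always equal 1 on open walls. Define

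$$
M(u;A)=p|A|-\mathbb E\log Z_A(\sigma^u)-\tfrac12s(u;\partial'A).
$$

For a box $B$ we have $|M(u;B)|\le C|\partial B|$. Also

$$
|M(u;A)-M(u';A)|\le C\,\#\{x\in\partial'A:\ u(x)\ne u'(x)\}.\tag{2.2}
$$

A pure phase has almost no cost, even in a region whose volume is much larger than its area.

**Lemma 2.5.** *Let the ambient set be $\mathbb R^d$. Let $A$ be a union of blocks from the lattice tiling generated by a box with all sides at least $R$. Then $|M(i;A)|\le\varepsilon_R|\partial A|$.*

*Proof.* All entropies refer to $\mu_i$. The Gibbs property gives

$$
M(i;A)=h_i|A|-S(\sigma_A\mid\sigma_{\partial A})-\tfrac12s(i;\partial A).
$$

Order the closed blocks lexicographically. Let $\mathcal P_B$ be the union of all blocks preceding $B$, and $\mathcal P_B^A$ the union of those which belong to $A$. The formula for specific entropy, applied to the block lattice, reads $S(\sigma_B\mid\sigma_{\mathcal P_B})=h_i|B|$.

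Let $T_B^-$ and $T_B^+$ be the unions of the lower and of the upper faces of $B$ which lie in $\partial A$. Each of these two families carries exactly half of $s(i;\partial A)$. Since $T_B^-\subset\mathcal P_B$, the chain rule gives

$$
S(\sigma_A)=\sum_{B\subset A}S(\sigma_B\mid\sigma_{\mathcal P_B^A})\ge\sum_{B\subset A}\Big(h_i|B|+S(\sigma_{T_B^-}\mid\sigma_{\mathcal P_B^A})\Big).
$$

By the Markov property, conditioning on $\partial A$ is the same as conditioning on everything outside the interior of $A$. Hence

$$
S(\sigma_A\mid\sigma_{\partial A})\le\sum_{B\subset A}S(\sigma_B\mid\sigma_{\mathcal P_B},\sigma_{T_B^+})=\sum_{B\subset A}\Big(h_i|B|-S(\sigma_{T_B^+}\mid\sigma_{\mathcal P_B})\Big).
$$

Apply Lemma 2.4 with $K=\lfloor\sqrt R\rfloor$ to the entropies of $T_B^\pm$ and to $S(\sigma_{\partial A})$. In each case only sites near the edges of blocks are irregular. Up to an error $\varepsilon_R|\partial A|$, we obtain

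$$
S(\sigma_A)\ge h_i|A|+\tfrac12s(i;\partial A),\qquad S(\sigma_{\partial A})=s(i;\partial A),\qquad S(\sigma_A\mid\sigma_{\partial A})\le h_i|A|-\tfrac12s(i;\partial A).
$$

The first two relations bound $M$ from above, and the third bounds it from below. ∎

Now cut a box $B$ into regions $A_1,\dots,A_m$. Let $\Gamma$ be the union of the plaquettes between different regions, and $\Lambda$ the set of frozen sites of $B$. Then

$$
M(u;B)\le\sum_jM(u;A_j)+s(u;\Gamma)-S(\sigma^u_\Gamma\mid\sigma^u_\Lambda).\tag{2.3}
$$

This is the finite volume variational principle for $\log Z_B$. The trial law is the patchwork on $\Gamma$, conditioned on $\sigma_\Lambda^u$, completed by the Gibbs law inside each $A_j$.

### 2.3 Representation of the surface tension

*Proof of Proposition 1.1.* Fix $i,j,n$. Let $u_t=i$ on $\{x\cdot n\le t\}$ and $u_t=j$ elsewhere. Let $I$ be the open interval of those $t$ for which $\{x\cdot n=t\}$ meets the open unit cube. Let $\alpha(t)$ be the area of this section, so that $\int_I\alpha=1$. Put

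$$
f_L(t)=L^{1-d}M(u_{Lt};[0,L]^d),\qquad\tau_L=\int_If_L,\qquad\tau=\liminf_{L\to\infty}\tau_L.
$$

The $f_L$ are bounded. By (2.2), $|f_L(t)-f_L(t')|\le C_n(|t-t'|+1/L)$ on $I$. We claim that

$$
f_L\to\tau\alpha\quad\text{uniformly on }I.\tag{2.4}
$$

Fix $R$, and cut $[0,L]^d$ by the grid of mesh $R$. In each direction, enlarge the last interval to absorb the remainder. Keep as separate regions the cells in the last layers and the cells meeting $\{x\cdot n=Lt\}$. Merge the others into two regions, one on each side of the hyperplane. The total area of all these regions is at most $CL^{d-1}$.

Apply (2.3), then Lemma 2.4 with $K=\lfloor\sqrt R\rfloor$, and Lemma 2.5 to the regions on which $u_{Lt}$ is constant. For almost every $t$,

$$
L^{d-1}f_L(t)\le R^{d-1}\sum_y(f_R1_I)\Big(\frac{Lt-y\cdot n}{R}\Big)+\varepsilon_RL^{d-1}+CR^{d-1}a_1(t)+Ca_2(t).
$$

Here $y$ runs over the corners of the cells outside the last layers. The number of last layer cells meeting the hyperplane is $a_1(t)$, and the number of sites of the grid within distance $CK$ of it is $a_2(t)$. By Fubini,

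$$
\int a_1\le C(L/R)^{d-2},\qquad\int a_2\le C(K/R)L^{d-1}.
$$

Integrate over an interval $I'\subset I$. Up to $O((L/R)^{d-1})$ exceptions, the terms of the sum contribute either $0$ or $\tau_RR/L$. The number of terms of the second kind is $(L/R)^d\int_{I'}\alpha+O((L/R)^{d-1})$. Therefore

$$
\limsup_{L\to\infty}\int_{I'}f_L\le\tau_R\int_{I'}\alpha+\varepsilon_R.
$$

Let $R\to\infty$ along a sequence with $\tau_R\to\tau$. Every uniform limit point $f$ of $(f_L)$ then satisfies $f\le\tau\alpha$. It also satisfies $\int f\ge\tau=\int\tau\alpha$. This proves (2.4).

For the central hyperplane, Lemma 2.4 replaces $s(u;\partial Q)$ by $S(\sigma^u_{\partial Q})$ with error $o(L^{d-1})$. So the limit exists and equals $\tau$. Continuity and symmetry follow from (2.2), applied to central hyperplanes. ∎

### 2.4 Representation of the wall free energy

Consider a box with base $[0,L]^{d-1}$ and height $l\in[L,2L]$, standing on a wall $F$ of either kind. Let $f(L,l)=L^{1-d}M(i;\text{box})$. We claim that

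$$
f(L,l)\to w_F(i)\quad\text{uniformly in }l.\tag{2.5}
$$

*Proof of (2.5) and of Proposition 1.2.* Fix $R$ and $l_0\in[R,2R]$. Cut the box by the grid with horizontal mesh $R$ and vertical mesh $l_0$, again enlarging the last intervals. Keep separate the cells touching the wall and those in the last layers, and merge the others. By (2.3) and Lemmas 2.4 and 2.5,

$$
f(L,l)\le f(R,l_0)+\varepsilon_R+O(R/L).
$$

The upper limit of $f$ is thus at most its lower limit. For a substrate, Lemma 2.4 gives the formula in Proposition 1.2.

For an open wall take $l=L$. The labelling is then constant, or flat with its hyperplane half a lattice step from the wall. The quantity $M$ differs from its value in $\mathbb R^d$ only by the term $\frac12s_1^kL^{d-1}$ of the base. Lemma 2.5 and (2.4) identify the limit as (1.2). ∎

## 3. Renormalization

In this section we write $\mathbb P_N$ for the Gibbs measure with any convenient boundary condition. All estimates tolerate a factor $e^{CN^{d-1}}$. In particular, we may change $N$ by a bounded amount or pass to a torus. Grouping does not affect (B), since replacing $g$ by its average over a group moves $\rho_N$ by $o(1)$.

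### 3.1 Local averages

**Lemma 3.1.** *Assume (A). Let $f$ be a local function with $\mu_i(f)\le0$ for all $i$. For every cube $Q\subset D$ and every $\varepsilon>0$, there is $c>0$ such that for large $N$*

$$
\mathbb P_N\Big(\sum_{x\in NQ}f\circ\theta_x>\varepsilon N^d\Big)\le e^{-cN^d}.
$$

*Proof.* The right derivative at $t=0$ of the pressure of $\Phi-tf$ is $\max_i\mu_i(f)\le0$ [Ge]. Use the exponential Chebyshev inequality with a small $t>0$. ∎

For any local $f$, the lemma applies to $\pm(f-\sum_i\mu_i(f)g_i)$. It also applies to $-g_i$ and to $\pm(1-\sum_ig_i)$. So, outside an event of volume order probability, the profile of $f$ is weakly close to $\sum_i\mu_i(f)\rho_{N,i}$, and $\rho_N$ is weakly close to a function with values in the probability simplex.

### 3.2 Mesoscopic phase labels and tightness

A *label* is a local function $\ell$ with values in a finite set containing $0,1,\dots,q$. Put $\ell_x=\ell\circ\theta_x$. Let $\Lambda_N$ be a box, comprising all but a boundary layer of bounded width, on which the labels depend only on interior spins of $D_N$.

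A *contour* is a $*$-connected component of $\{\ell=0\}\cap\Lambda_N$. Its diameter is the number of sites on the longest side of its bounding box. Let $X_k$ be the total number of sites in contours of diameter at least $k$. Fix $\kappa\le1/e$ with $\sum_{k\ge1}k^{d-1}\kappa^k\le1/4$.

**Proposition 3.2.** *Assume (A). Then (B) holds if, after some grouping, there is a label such that:*

* (L1) *nearest neighbours never carry different nonzero labels;*
* (L2) *$\mu_i(\ell=i)\ge3/4$ for every $i$;*
* (L3) *$\mathbb E_Ne^{X_k}\le\exp(CN^{d-1}+\kappa^kN^d)$ for all $k\ge1$ and all large $N$.*

The separation of small and large contours in the proof comes from [BIV1, BIV2].

*Proof.* Call a site *$k$-clean* if it lies in the bounding box of no contour of diameter at most $k$. The bounding boxes of the contours of diameter exactly $j$ cover at most $j^{d-1}X_j$ sites.

Let $f_{i,k}$ be the local function indicating that the origin is $k$-clean and has label $i$. Estimate (L3) also holds under $\mu_i$, where Jensen's inequality gives $\mathbb EX_j\le CN^{d-1}+\kappa^jN^d$. Letting $N\to\infty$ and using (L2), we get

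$$
\mu_i(f_{i,k})\ge\tfrac12\quad\text{for all }k.\tag{3.1}
$$

Suppose that the limit in (B) is finite at some $\rho\in\mathcal X$. We show that $\rho\in BV$. By (L3) and a union bound, the inequalities

$$
X_k\le\kappa^kN^d+aN^{d-1}\quad\text{for all }k\tag{3.2}
$$

fail with probability at most $Ne^{(C-a)N^{d-1}}$. Take $a$ large. By Lemma 3.1 and a diagonal argument, there are configurations, along a subsequence of $N$, which satisfy (3.2) and for which $\rho_N\to\rho$. They can be chosen so that the profile of every $f_{i,k}$ converges weakly to $\sum_j\mu_j(f_{i,k})\rho_j$. Moreover, $\rho$ takes values in the simplex. By (3.1), the limit of $f_{i,k}$ is at least $\rho_i/2$.

Put $k_N=\lceil\log N\rceil$. By (3.2), at most $(\varepsilon_k+o(1))N^d$ sites are $k$-clean but not $k_N$-clean, and $X_{k_N}\le(a+1)N^{d-1}$.

Let $x,y$ be $k_N$-clean sites with different nonzero labels. By (L1), the zeros separate them in $\Lambda_N$. Minimal cutsets in a box are $*$-connected [Ti], so a single contour separates them. Its diameter exceeds $k_N$, since otherwise $x$ and $y$ could be joined outside its bounding box. Thus every path from $x$ to $y$ meets a contour of diameter greater than $k_N$.

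For a fixed displacement $z$, use the translates of one monotone path from $0$ to $z$. There are then at most $|z|_1(a+1)N^{d-1}$ such pairs $(x,x+z)$. Sum over $|z|_\infty\le sN$, let $N\to\infty$, and then let $k\to\infty$. Weak convergence passes to tensor products, so

$$
\iint_{|x-y|_\infty\le s}\ \sum_{i\ne j}\rho_i(x)\rho_j(y)\,dx\,dy\le C(a+1)s^{d+1}.
$$

Dividing by $s^d$ and letting $s\to0$ shows that $\rho_i\rho_j=0$ almost everywhere for $i\neq j$. Hence $\rho$ is a partition. The same inequality now bounds the $L^1$ norm of the gradient of the mollification of $\rho$ at scale $s$, uniformly in $s$. Therefore $\rho\in BV$. ∎

### 3.3 The Pirogov–Sinai regime

*Proof of Theorem 1.5(i).* After grouping, the ground states are constant. Set $\ell_x=m$ if $\sigma$ equals the ground state $m$ on $x+[-1,1]^d$, and $\ell_x=0$ if there is no such $m$. Then (L1) holds. Contours, together with the spins they carry, are those of Pirogov–Sinai theory.

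We use the following results of that theory [PS, Za]. Given any $b$, they hold when $\beta$ is large and $\Phi_1$ is small.

1. The Boltzmann weight factorizes over the contours $\gamma$ and the sites with nonzero label. The factor of $\gamma$ is at most $e^{(p-b)\#\gamma}$.
2. For every ground state and every finite set $V$, the diluted partition function is at most $e^{p\#V+\#\partial V}$. It sums over the configurations with that exterior label whose contours, with their interiors, lie in $V$ and do not touch $V^c$.
3. The ergodic Gibbs measures are exactly the phases $\mu_1,\dots,\mu_q$ of the stable ground states. To sample $\mu_i$, take a hard-core gas of contours with translation invariant activities at most $e^{-b\#\gamma}$. Keep its exterior contours, and fill their interiors independently with finite volume Gibbs laws.

For large $b$, the contour gas in item 3 is a factor of an i.i.d. field, by the loss network construction of [FFG]. Filling the interiors is a further factor operation. This proves (A). Item 3 also gives (L2).

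To prove (L3), impose a ground state boundary condition and fix the family of contours of diameter at least $k$. No remaining contour can surround a member of this family. So item 2 applies to each component of the complement of the family. The total partition function is at least $e^{pN^d-CN^{d-1}}$. Hence the probability of the family is at most

$$
e^{CN^{d-1}}\prod_\gamma e^{-(b-C)\#\gamma}.
$$

At most $C^j$ contours of size $j$ contain a given site, with $C$ independent of $b$. Summing over families gives

$$
\mathbb E_Ne^{X_k}\le\exp\Big(CN^{d-1}+N^d\sum_{j\ge k}\big(Ce^{1+C-b}\big)^j\Big).
$$

For large $b$ this is (L3). ∎

### 3.4 Positive definite bond weights

We work on the torus of side $N$, where $N$ is divisible by a suitable fixed integer. The model is reflection positive in the hyperplanes bisecting bonds.

The plan is to show that mixing the phases at scale $K$ costs at least $cK^{d-2}$ per block. This diverges for $d\ge3$, which is enough for a Peierls argument. We first extend the Gaussian domination of [FSS] to general local observables.

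**Lemma 3.3.** *Let $f$ be a local function which is odd under the reflection in a hyperplane bisecting bonds. Then, for all real $(h_x)$,*

$$
\mathbb E_N\exp\sum_xh_x\,f\circ\theta_x\le\exp\Big(C_f\sum_xh_x^2\Big).
$$

*Proof.* Regard the direction of the reflection as time. Let $\mathbf U$ be the tensor product of the bond matrices between two successive slices. Let $\mathbf V$ be the diagonal matrix of the weights inside a slice. The transfer matrix $\mathbf T=\mathbf U^{1/2}\mathbf V\mathbf U^{1/2}$ is positive definite.

Conjugation by $\mathbf U^{1/2}$ preserves the support of a local operator. Conjugation by $\mathbf T^{\pm1}$ enlarges it by at most one lattice step.

Let $f$ be supported in a cube of side $2m$ which is symmetric about the hyperplane. Number its slices $1,\dots,2m$. For a product $\varphi=\prod_t\varphi_t$ of functions of these slices, define

$$
\mathbf O[\varphi]=\mathbf T^{-m}\prod_{t=1}^{2m}\big(\mathbf U^{1/2}\varphi_t\mathbf V\mathbf U^{1/2}\big)\,\mathbf T^{-m}=\prod_{t=1}^{2m}\mathbf T^{t-1-m}\,\mathbf U^{1/2}\varphi_t\mathbf U^{-1/2}\,\mathbf T^{m+1-t},
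$$

and extend $\mathbf O$ linearly. The first expression shows that $\mathbf O[1]=I$, and that reflecting $\varphi$ transposes $\mathbf O[\varphi]$. The second shows that $\mathbf O[\varphi]$ is a fixed local operator, independent of $N$, supported within distance $m$ of the spatial support of $\varphi$. It also shows that $\mathbf O$ is multiplicative on functions whose enlarged supports are disjoint.

Since $\mathbf O[f]$ is real and antisymmetric, $\|I+h\mathbf O[f]\|\le1+Ch^2$. Expanding the exponential for $|h|\le1$, and using the bound $Ce^{C|h|}$ otherwise, we obtain

$$
\|\mathbf O[e^{hf}]\|\le e^{Ch^2}.
$$

By Hölder's inequality, we may assume that $h$ is supported on a coset of the lattice with period $2m$ in time and $6m$ in space. The expectation then equals

$$
\operatorname{Tr}\prod_j(\mathbf T^m\mathbf O_j\mathbf T^m)\big/\operatorname{Tr}\mathbf T^N,
$$

where each $\mathbf O_j$ is a tensor product of operators $\mathbf O[e^{h_xf}]$. Hölder's inequality for Schatten norms bounds this by $\prod_j\|\mathbf O_j\|$. ∎

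*Proof of Theorem 1.5(ii).* We may assume that (A) holds for an even period $L_0$. From now on $x$ runs over the grouped torus, which has side $N'=N/L_0$, and $g_x$ denotes the corresponding translate of $g$.

*Step 1: Gaussian domination.* Translation by $L_0e_k$ is a product of two bond reflections. Hence each component of $g_{e_k}-g_0$ is a sum of two odd functions, to which Lemma 3.3 applies. After summation by parts, for each component $g^a$ and each $\varphi$ of zero mean,

$$
\mathbb E_N\,e^{\langle\varphi,g^a\rangle}\le e^{C\langle\varphi,(-\nabla^2)^{-1}\varphi\rangle}.\tag{3.3}
$$

Let $G_K(x)$ be the average of $g_y$ over $y\in x+[0,K)^d$, and let $\chi_K(\omega)$ be the Fourier multiplier of this averaging. Let $E(\omega)\asymp|\omega|^2$ be the symbol of $-\nabla^2$. Since $d\ge3$, dominated convergence gives

$$
J(K)=\int_{[-\pi,\pi]^d}\frac{|\chi_K|^2}{E}\,d\omega\longrightarrow0.
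$$

For $K\ge K_0$ we have $|\chi_K-\chi_{K_0}|^2\le CK^2E$. Take $\lambda=c/K^2$ with $c$ small. Linearize the square by a Gaussian integral and apply (3.3). This gives

$$
\begin{aligned}
\mathbb E_N\,e^{\lambda\|G^a_K-G^a_{K_0}\|_2^2}&\le\prod_{\omega\ne0}\Big(1-C\lambda\frac{|\chi_K-\chi_{K_0}|^2}{E}\Big)^{-1/2}\\
&\le\exp\Big(C\lambda N'^d\big(J(K)+J(K_0)+o(1)\big)\Big).
\end{aligned}\tag{3.4}
$$

*Step 2: Labels.* Set $\ell_z=i$ if $|G_K(x)-\mathbf e_i|<1/4$ for all $x\in Kz+[0,K]^d$, and $\ell_z=0$ if there is no such $i$. Neighbouring cubes intersect, so (L1) holds. The function $G_K$ is $C/K$-Lipschitz in $x$, so the ergodic theorem gives (L2) for large $K$.

Let $d(\cdot)$ be the distance to $\{\mathbf e_1,\dots,\mathbf e_q\}$. If $\ell_z=0$, the Lipschitz bound first provides a site of the cube with $d(G_K)\ge1/4$. It then provides $cK^d$ sites with $d(G_K)\ge1/8$.

For large $K$, the event $\{\ell_z=0\}$ depends on a cube of side $3K$. Let $\mathcal D$ be the event obtained by reflecting it into all cubes of the corresponding tiling. On $\mathcal D$ the label vanishes on $z+6\mathbb Z^d$. Hence

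$$
\sum_xd(G_K(x))^2\ge c_1N'^d,
$$

with $c_1$ independent of $K$. It follows that, on $\mathcal D$,

$$
\sum_xd(G_{K_0}(x))^2\ge\tfrac14c_1N'^d\qquad\text{or}\qquad\|G_K-G_{K_0}\|_2^2\ge\tfrac14c_1N'^d.
$$

Fix $K_0$ so large that $\mu_i(d(G_{K_0})^2)\le c_1/8$ for all $i$, and that $J(K)$ is small compared with $c_1/q$ for all $K\ge K_0$. Lemma 3.1 bounds the first alternative and (3.4) bounds the second. For large $K$, and then large $N$,

$$
\mathbb P_N(\mathcal D)\le\exp(-cN'^d/K^2).
$$

*Step 3: Peierls estimate.* Any set $X$ of label positions has at least $3^{-d}\#X$ elements in one class modulo 3. The chessboard estimate [FILS] therefore gives

$$
\mathbb P_N(\ell=0\text{ on }X)\le\mathbb P_N(\mathcal D)^{(K/N')^d\,\#X}\le e^{-cK^{d-2}\#X}.
$$

For large $K$, summing over families of $*$-connected sets as in Subsection 3.3 proves (L3). Proposition 3.2 concludes the proof. ∎

## 4. The proofs

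Throughout Subsections 4.1–4.3 we assume only (A). We fix $u\in BV$ and write $\mathcal E_\delta=\{\operatorname{dist}(\rho_N,u)<\delta\}$.

### 4.1 Approximation result

Let $\mathfrak m_u$ be the signed measure $\tau_{u^-u^+}(n)\,\mathcal H^{d-1}|_{J_u}$. Let $1/r$ be a large integer. We use two kinds of points $z\in r\mathbb Z^d$.

* *Bulk points* lie in $[2r,1-2r]^d$. For them, $P_z=z+[-r,r]^d$.
* *Wall points* lie on a face $F$, at distance at least $2r$ from the other faces. For them, $P_z\subset D$ is the box with base $F\cap(z+[-r,r]^d)$ and height $2r$.

Put $\psi_z(x)=\prod_k(1-|x_k-z_k|/r)_+$. A partition is *flat* if it takes two values, separated by a hyperplane.

**Lemma 4.1.** *There are partitions $u_z$, constant or flat at bulk points and constant at wall points, such that, as $r\to0$,*

$$
\frac1r\sum_z|\{u\ne u_z\}\cap P_z|\to0,\qquad\sum_{\rm bulk}\int\psi_z\,d\mathfrak m_{u_z}+\sum_{\rm wall}r^{d-1}w_F(u_z)\to\mathcal W(u).
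$$

*The number of flat $u_z$ is $O(r^{1-d})$.*

*Proof.* We use the structure theory of sets of finite perimeter [AFP]. At almost every $x\in J_u$, the blow-ups of $u$ converge in $L^1_{\rm loc}$ to a flat partition $u^x$. The blow-ups of $\mathfrak m_u$ converge weakly to $\mathfrak m_{u^x}$, and $\mathcal H^{d-1}(J_u\cap B(x,r))\ge cr^{d-1}$ for small $r$.

By Egorov's theorem, these statements hold uniformly on a set $G\subset J_u$ with $\mathcal H^{d-1}(J_u\setminus G)<\varepsilon$. As test functions we use the rescaled $\psi_z$, which form a relatively compact family.

If $z$ is a bulk point and $P_z$ contains some $x\in G$, take $u_z=u^x$. The density bound shows that there are at most $Cr^{1-d}\mathcal H^{d-1}(J_u)$ such points. For each of them, uniformly,

$$
r^{-1}|\{u\ne u_z\}\cap P_z|+\Big|\int\psi_z\,d(\mathfrak m_u-\mathfrak m_{u_z})\Big|=o(r^{d-1}).
$$

At all other points, let $u_z$ be the most frequent value of $u$ in $P_z$. By the Poincaré inequality, the left side above is at most $C\mathcal H^{d-1}(J_u\cap P_z)$. At wall points, the trace inequality gives the same bound for the area of $\{u\ne u_z\}\cap P_z\cap F$. These errors add up to at most

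$$
C\varepsilon+C\,\mathcal H^{d-1}\big(J_u\cap\{\operatorname{dist}(\cdot,\partial D)\le2r\}\big).
$$

The last term tends to zero. The $\psi_z$ form a partition of unity away from the boundary of $D$, and also on each face away from its edges. Let $\varepsilon\to0$ slowly as $r\to0$. ∎

Choose labellings $u_N$ of $D_N$ which, after rescaling, converge to $u$ in $L^1$. Let $\pi_N$ be the law of the patchwork $\sigma^{u_N}$. It is admissible.

Put $R=\lfloor rN\rfloor$. For $a\in\{0,\dots,R-1\}^d$, let $\Gamma_a$ be the union of the sections $D_N\cap\{x_k=t\}$ with $t\equiv a_k\pmod R$ and $R\le t\le N-R$. This grid cuts $D_N$ into cells $Q$. Write $\langle\cdot\rangle$ for the average over $a$. A given site belongs to $\Gamma_a$ for at most a fraction $d/R$ of the offsets.

For an admissible law $\nu$, define

$$
\mathcal F_a(\nu)=pN^d-\sum_Q\nu(\log Z_Q)-S_\nu(\sigma_{\Gamma_a}\mid\xi).
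$$

By the chain rule, $\mathcal F_N(\nu)-\mathcal F_a(\nu)$ is the mean relative entropy of the conditional law of the remaining spins, given $\sigma_{\Gamma_a}$ and $\xi$, with respect to the Gibbs law. In particular, it is nonnegative.

We attach a model labelling $u_Q$ to each cell.

* A cell touching no face has the form $y+[0,R]^d$. Take $u_Q=u_z(\cdot/N)$, where $y/N\in z+[-r,0]^d$ up to rounding.
* A cell touching exactly one face is attached to a wall point $z$ in the same way, using its base.
* The $O(r^{2-d})$ remaining cells get $u_Q=1$.

As always, the value on open faces is reset to 1. Let

$$
b_a=\sum_Q\#\{x\in\partial'Q:\ u_N(x)\ne u_Q(x)\}.
$$

Write $o_r(1)$ for a quantity which vanishes when first $N\to\infty$ and then $r\to0$.

**Lemma 4.2.** $\ \langle b_a\rangle=o_r(1)N^{d-1}$ *and* $\langle\mathcal F_a(\pi_N)\rangle=(\mathcal W(u)+o_r(1))N^{d-1}$.

*Proof.* The cells attached to $z$ lie in $NP_z$, up to rounding. Therefore

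$$
N^{1-d}\langle b_a\rangle\le\frac Cr\sum_z|\{u\ne u_z\}\cap P_z|+Cr+o(1).
$$

Lemma 4.1 gives the first assertion.

Each corner $y$ of an interior cell occurs for exactly one offset. By (2.4) and Lemma 2.5, the cells attached to a bulk point $z$ contribute to $N^{1-d}\langle\sum_QM(u_Q;Q)\rangle$ the limit

$$
r^{-d}\int_{z+[-r,0]^d}\mathfrak m_{u_z}(y+[0,r]^d)\,dy=\int\psi_z\,d\mathfrak m_{u_z}.
$$

Cells with a face inside the hyperplane of $u_z$ form a vanishing fraction and do not matter here. By (2.5), a wall point contributes $r^{d-1}w_F(u_z)$. The remaining cells contribute $O(r)$. Lemma 4.1 and (2.2) now give

$$
\Big\langle\sum_QM(u_N;Q)\Big\rangle=(\mathcal W(u)+o_r(1))N^{d-1}.
$$

Finally,

$$
\mathcal F_a(\pi_N)=\sum_QM(u_N;Q)+s(u_N;\Gamma_a)-S(\sigma^{u_N}_{\Gamma_a}\mid\xi).
$$

For fixed $K$, only $o(N^d)$ sites have a $3K$-neighbourhood on which $u_N$ is not constant. So, for fixed $r$, the mean number of irregular sites of $\Gamma_a$ is $o(N^{d-1})$. By Lemma 2.4, with $K\to\infty$ after $N$, the last two terms cancel on average up to $o(N^{d-1})$. ∎

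### 4.2 The lower bound

**Proposition 4.3.** *For every $\delta>0$, $\ \limsup_N\mathbb EY_N(\mathcal E_\delta)\le\mathcal W(u)$.*

*Proof.* Sample $\sigma^1,\dots,\sigma^q$. Use the patchwork $\sigma^{u_N}$ on $\Gamma_a$ and on the open faces. Fill the cells independently, using in $Q$ the Gibbs law with boundary condition $\sigma^{u_Q}$. Call the resulting law $\nu_a$.

The boundary conditions used for filling differ from the actual ones in at most $b_a$ places. So the conditional density with respect to the true Gibbs law is at most $e^{Cb_a}$. By Lemma 4.2, for some offset $a$,

$$
\mathcal F_N(\nu_a)\le\mathcal F_a(\pi_N)+Cb_a\le(\mathcal W(u)+o_r(1))N^{d-1}.
$$

Inside an interior cell with $u_Q\equiv i$, the law is exactly $\mu_i$. Such cells fill all but a fraction $O(r)$ of the volume, and their labels approximate $u$ by Lemma 4.1. For small $r$, the ergodic theorem therefore gives $\nu_a(\mathcal E_\delta)\to1$.

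Apply the variational principle separately on $\mathcal E_\delta$ and on its complement. Since $Y_N\ge-C$ for every event,

$$
N^{1-d}\mathcal F_N(\nu_a)\ge\nu_a\big(1_{\mathcal E_\delta}Y_N(\mathcal E_\delta)\big)-C\nu_a(\mathcal E_\delta^c)-N^{1-d}\log2.
$$

The event $\mathcal E_\delta$ involves no boundary spin. Hence the oscillation of $Y_N(\mathcal E_\delta)$ as a function of $\xi$ is at most $C$. The last inequality thus shows that $Y_N(\mathcal E_\delta)$ is bounded, and we may remove the indicator at a cost $o(1)$. Let $r\to0$. ∎

### 4.3 The upper bound

**Proposition 4.4.** $\ \lim_{\delta\to0}\liminf_N\mathbb EY_N(\mathcal E_\delta)\ge\mathcal W(u)$.

*Proof.* Let $\nu$ be the admissible law which, given $\xi$, equals $\mathbb P_N^\xi(\cdot\mid\mathcal E_\delta)$. Then $\mathcal F_N(\nu)=N^{d-1}\mathbb EY_N(\mathcal E_\delta)$, which is $O(N^{d-1})$ by Proposition 4.3.

The patchwork also satisfies the hypotheses of Lemma 2.2. Indeed, $\rho_N\to u$ in probability by the ergodic theorem. Its energy is $\sum_i\mu_i(\Phi)\#\{u_N=i\}+o(N^d)$. Its entropy is at least $\sum_ih_i\#\{u_N=i\}$, because $S(\sigma^i_X)\ge h_i\#X$ for every finite $X$. Thus $\mathcal F_N(\pi_N)\le o(N^d)$.

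Given $\varepsilon>0$, take $\delta$ small. Lemma 2.2 couples $\nu$ and $\pi_N$ with the same $\xi$ and with disagreement probabilities satisfying $\sum_xb_x\le\varepsilon N^d$. Each $\log Z_Q$ is Lipschitz in its boundary spins. With (2.1) and the Cauchy–Schwarz inequality, this gives

$$
\big\langle|\mathcal F_a(\nu)-\mathcal F_a(\pi_N)|\big\rangle\le C\Big\langle\sum_{x\in\Gamma_a}\sqrt{b_x}\Big\rangle\le\frac{C\sqrt\varepsilon}{r}N^{d-1}.
$$

Since $\mathcal F_N(\nu)\ge\langle\mathcal F_a(\nu)\rangle$, Lemma 4.2 yields

$$
\mathbb EY_N(\mathcal E_\delta)\ge\mathcal W(u)+o_r(1)-C\sqrt\varepsilon/r.
$$

Let $N\to\infty$, $\delta\to0$, $\varepsilon\to0$ and $r\to0$, in this order. ∎

### 4.4 Proof of Theorems 1.3 and 1.4

*Proof of Theorem 1.3.* Changing one spin of $\xi$ changes $Y_N(\mathcal E_\delta)$ by at most $CN^{1-d}$. Tile the open faces, away from their edges, by squares of side $K$. Applying Lemma 2.3 tile after tile couples $\xi$ to a field with independent tiles. The expected number of disagreements is at most $\varepsilon_KN^{d-1}+O(KN^{d-2})$.

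For the field with independent tiles, the Efron–Stein inequality bounds the variance of $Y_N(\mathcal E_\delta)$ by $C(K/N)^{d-1}$. Hence $Y_N(\mathcal E_\delta)-\mathbb EY_N(\mathcal E_\delta)\to0$ in $L^1$. Together with Propositions 4.3 and 4.4, this proves (i).

Under (B), we have for every $\rho\in\mathcal X$

$$
\mathcal W(\rho)=\sup_{\delta>0}\liminf_N\mathbb EY_N\big(\operatorname{dist}(\rho_N,\rho)<\delta\big).
$$

So $\mathcal W$ is lower semicontinuous. Part (i) gives the large deviation lower bound for $Z_N^\xi$ on open sets. Closed sets are compact, so a finite cover by small balls gives the upper bound. Taking the whole of $\mathcal X$ identifies the normalization as $\min\mathcal W$.

Finally, suppose that $\tau_{ij}(n)+\tau_{ji}(n)\le0$ for some $i\ne j$. Fill a small cube having a face normal to $n$ with ever thinner alternating layers of $i$ and $j$. Their energy stays bounded above. Their weak limit is not a partition, which contradicts lower semicontinuity. ∎

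*Proof of Theorem 1.4(i).* By compactness $\mathcal M_v$ is nonempty. Let $w_v$ be the minimal value, and fix $u\in\mathcal M_v$. We may assume that $m_1<m_2$. We first prove that, in probability,

$$
\liminf_NN^{1-d}\log\mathbb P_N^\xi(\mathcal N=t_N)\ge-(w_v-\min\mathcal W).\tag{4.1}
$$

For small $\eta$, choose cubes $Q_1,Q_2$ of side $\eta$ inside $D$ such that $u=i$ on at least three quarters of $Q_i$. Sample $\sigma$ from $\mathbb P_N^\xi(\cdot\mid\mathcal E_\delta)$, with $\delta$ small depending on $\eta$.

If $\mathcal N<t_N$, overwrite $NQ_1$ with an independent sample of $\mu_2$, one site at a time in lexicographic order. Otherwise overwrite $NQ_2$ with a sample of $\mu_1$. By Lemma 3.1 and the ergodic theorem, the particle number crosses $t_N$ with probability at least $1/2$. Some intermediate configuration then has $|\mathcal N-t_N|\le C$.

At each stage, the overwritten set has boundary at most $C(\eta N)^{d-1}$. Any two Gibbs laws on this set have ratio at most $e^{C(\eta N)^{d-1}}$. So each of the at most $2N^d$ possible stages has a law bounded by $e^{C(\eta N)^{d-1}}\mathbb P_N^\xi/\mathbb P_N^\xi(\mathcal E_\delta)$. Therefore

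$$
\mathbb P_N^\xi(|\mathcal N-t_N|\le C)\ge\frac{1}{4N^d}\,e^{-C(\eta N)^{d-1}}\,\mathbb P_N^\xi(\mathcal E_\delta).
$$

The limiting density lies strictly inside the range of $\mathfrak n$, and this range is an interval. We can thus reach $\mathcal N=t_N$ by changing a bounded number of spins, which loses only a power of $N$. Theorem 1.3 and $\eta\to0$ give (4.1).

On $\{\mathcal N=t_N\}$, Lemma 3.1 gives $|\int\rho_{N,2}-v|\le\delta$ outside an event of volume order probability. By compactness and lower semicontinuity, for small $\delta$ the infimum of $\mathcal W$ over the closed set

$$
\Big\{\rho:\ \operatorname{dist}(\rho,\mathcal M_v)\ge\varepsilon,\ \Big|\int\rho_2-v\Big|\le\delta\Big\}
$$

exceeds $w_v$. The large deviation upper bound and (4.1) complete the proof. ∎

*Proof of Theorem 1.4(ii).* Write $V=\{u=2\}$, with outer normal $n$. By (1.2),

$$
\mathcal W(V)-\mathcal W(\emptyset)=\int_{\partial^*V\cap\{x_d>0\}}\tau(n)\,d\mathcal H^{d-1}+\Delta\,\mathcal H^{d-1}(\partial^*V\cap\{x_d=0\}).
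$$

Approximate a flat interface by corrugated ones. Lower semicontinuity then shows that the homogeneous extension of $\tau$ is convex, as in [AB]. So $\tau$ is the support function of $\mathcal K$. This body has nonempty interior, because $\tau(n)+\tau(-n)>0$ for all $n$.

Lifting a box off the substrate by a vanishing amount gives $\Delta\le\tau(-e_d)$. Letting a film on the substrate shrink to nothing gives $\Delta+\tau(e_d)\ge0$.

The remaining comparison is that of [BIV2]. If $\Delta>-\tau(e_d)$, then $\mathcal K_\Delta$ has nonempty interior. Its support function satisfies $\tau_\Delta\le\tau$ and $\tau_\Delta(-e_d)=\Delta$. Hence

$$
\mathcal W(V)-\mathcal W(\emptyset)\ge\int_{\partial^*V}\tau_\Delta(n)\,d\mathcal H^{d-1},
$$

with equality for the dilates of $\mathcal K_\Delta$ resting on the substrate.

By Wulff's theorem and its uniqueness statement [FM], the only minimizers of the right side at volume $v$ are the translates of the appropriate dilate of $\mathcal K_\Delta$. If $\Delta<\tau(-e_d)$, this body has a base of positive area, and lifting it strictly increases $\mathcal W$. If $\Delta=\tau(-e_d)$, all its positions in $D$ have the same energy. ∎

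**Remark 4.5.** Theorem 1.4 implies the $\mathbb L_1$-convergence of mesoscopic densities considered in [BIV2]. Average $\mathfrak n$ over cubes of a large fixed side $K_0$. By Lemma 3.1, the result is $L^1$-close to a function with values in $[m_1,m_2]$. If such a function is weakly close to the two-valued function $m_u$, it is also $L^1$-close to it. This holds uniformly over $u\in\mathcal M_v$, since $\mathcal M_v$ is compact in $L^1$. Further averaging, over any scale $K$ with $K_0\ll K\ll N$, preserves the closeness.
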